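\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sb}{\overline{\Sigma}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\re}{Re}

\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{On the space of minimal surfaces of bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the complete two-sided minimal surfaces in $\RR^3$ of Morse index at most $k$, normalized at a point of largest curvature, form a finite simplicial complex. In particular, the embedded minimal surfaces of finite total curvature and given genus fall into finitely many deformation families, and so do the unbranched framed minimal or Bryant surfaces of given index. One ingredient is a B\'ezout theorem for these transcendental surfaces: two different non-flat complete minimal surfaces of indices $k_1,k_2$ have fewer than $(3k_1+2)(3k_2+2)$ points of tangency, counting multiplicity. The same method bounds the genus of a minimal surface in $\RR^4$ by its density and the degree of any one non-constant Gauss map.
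\end{abstract}

\maketitle

\section{Introduction}

A basic aim of the variational theory of minimal surfaces is to describe all the examples of a given Morse index. For a complete two-sided minimal surface in $\RR^3$, finite index is equivalent to finite total curvature by a theorem of Fischer-Colbrie \cite{FC}. Building on work of Ros \cite{Ros06}, Chodosh and Maximo \cite{CM} bounded the genus, the number of ends and their multiplicities in terms of the index. Maximo and Vargas Pallete \cite{MVP} extended this bound to \emph{framed} minimal and Bryant surfaces, and asked for a classification in low index.

These estimates leave finitely many topological types for each index. They do not say how many surfaces there are of each type, and that is unknown even for embedded surfaces, apart from a few types (\cite{Schoen}, \cite{LR91}, \cite{Costa}). P\'erez and Ros \cite{PR} described the moduli space of embedded surfaces near a nondegenerate point, where it is a real analytic manifold. Ros \cite{Ros95} and Traizet \cite{Tra04} studied how it fails to be compact, and Traizet \cite{Tra02} constructed many families near its boundary; see also the survey \cite{HK}. Local analyticity and weak compactness do not prevent infinitely many components from accumulating at a degenerate configuration. To our knowledge it was not known whether, for a fixed genus or a fixed index, the list of families is finite.

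We prove that it is. Throughout, surfaces are connected, oriented and non-flat. We call a complete immersed minimal surface \emph{simple} if it does not cover another oriented immersed surface with degree greater than one. Let $\MM_k$ be the set of simple complete minimal immersions $X:\Sigma\to\RR^3$ with $\Ind(\Sigma)\le k$, together with a point $p\in\Sigma$ such that
\begin{equation}\label{eq:normal}
X(p)=0,\qquad N(p)=e_3,\qquad \max_\Sigma|K|=|K(p)|=1 .
\end{equation}
Here $N$ is the unit normal, $K$ is the Gaussian curvature, and reparametrizations are identified. Every simple surface of index at most $k$ is similar to a member of $\MM_k$; the normalization is a variant of that in \cite[Section 5.1]{HK}. Near $p$ the surface is the graph of a function over the horizontal disk of radius $1/4$. We give $\MM_k$ the topology of smooth convergence of these functions.

\begin{maintheorem}\label{thm:complex}
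For every $k$, the space $\MM_k$ is homeomorphic to a finite simplicial complex. The complex can be chosen so that the following are constant on each open simplex:
\begin{itemize}
\item the genus, the number of ends and their multiplicities;
\item the Morse index and the nullity;
\item the property of being embedded or not;
\item the homeomorphism type of the pair $(\RR^3,X(\Sigma))$.
\end{itemize}
\end{maintheorem}

No nondegeneracy or symmetry is assumed. The last item shows that the index controls how a surface intersects itself, and not only its intrinsic topology.

We say that two members of a class of surfaces are in the same \emph{deformation family} if they are joined, within the class, by a path along which the genus and the orders of the ends are constant, and the punctured Riemann surface and the Weierstrass data vary continuously.

\begin{maincor}\label{cor:families}
Each of the following classes consists of finitely many deformation families:
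\begin{enumerate}
\item the complete minimal surfaces immersed in $\RR^3$ with index $k$;
\item the two-sided, unbranched, framed minimal (or Bryant) surfaces of finite type and index $k$;
\item the complete embedded minimal surfaces in $\RR^3$ with finite total curvature and genus $g$.
\end{enumerate}
In particular, the last class has finitely many path components in the topology of smooth convergence on compact subsets of $\RR^3$.
\end{maincor}

Our second objective is quantitative. Surfaces of finite index are in general not algebraic, as the catenoid shows. We prove that their tangencies nevertheless obey an inequality of B\'ezout type. A \emph{tangency} of $X_1:\Sigma_1\to\RR^3$ and $X_2:\Sigma_2\to\RR^3$ is a pair $(p,q)$ with $X_1(p)=X_2(q)$ and equal tangent planes. If the surfaces are locally the graphs of $u_1,u_2$ over that plane and $u_1-u_2$ vanishes to order exactly $\mu+1$, we call $\mu=\mu(p,q)\ge1$ the \emph{multiplicity}. We write $d$ for the degree of the Gauss map and $\Theta$ for the density at infinity, which is the number of ends counted with multiplicity.

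\begin{maintheorem}\label{thm:bezout}
Let $\Sigma_1,\Sigma_2$ be complete minimal surfaces in $\RR^3$ with finite indices $k_1,k_2$ and with no oriented germ in common. Then the tangencies at which the two unit normals agree satisfy
\[
\sum\mu(p,q)\;<\;\Theta_1d_2+\Theta_2d_1\;\le\;\tfrac12(3k_1+2)(3k_2+2).
\]
\end{maintheorem}

If the two images are different, we may apply this to both orientations of $\Sigma_2$ and obtain the bound in the abstract. Theorem \ref{thm:bezout} also shows that a simple surface of index at most $k$ is determined by its Taylor polynomial of order $\lceil (3k+2)^2/2\rceil$ at any one point.

This is how the two theorems are related. Theorem \ref{thm:bezout} embeds the compact space $\MM_k$ in a Euclidean space of Taylor coefficients. We then show that the image is definable in an o-minimal structure, and hence can be triangulated.

We rely on several earlier ideas. Adding minimal surfaces at points with the same normal is the sum studied by Rosenberg and Toubiana \cite{RT}. We apply the monotonicity formula to the corresponding \emph{difference}, which passes through the origin at each tangency. The tameness of integrals depending on parameters is due to Comte, Lion and Rolin \cite{CLR} and to Cluckers and Miller \cite{ClM}, and the use of o-minimality to control periods is familiar from Hodge theory \cite{BKT}. To reach the index we use the description of Jacobi functions by Montiel and Ros \cite{MR} and by Ejiri and Kotani \cite{EK}. A recent approach to the index through period forms can be found in \cite{IPF}.

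\subsection{Some examples and limitations}
By \cite{LR89} and \cite{CM}, the only surfaces of index at most two are the catenoid and Enneper's surface. Thus $\MM_1=\MM_2$ consists of three circles, traced out by rotating about the vertical axis: one for Enneper's surface and one for each orientation of the catenoid. The embedded tori with three ends form a single family \cite{Costa}, which degenerates to catenoids. So the subset of $\MM_k$ with a given topology need not be closed.

Our results show that the classification is finite, but they do not carry it out. The proof gives no explicit bound on the number of families. It does not decide which topological types occur, and in particular it does not settle the Hoffman--Meeks conjecture. Bryant surfaces that are not framed are not covered.

\subsection{The case of $\RR^4$}
An oriented minimal surface in $\RR^4$ has two meromorphic Gauss maps, and one of them is constant exactly when the surface is a complex curve (see for instance \cite{SV}). The formula of Chern and Osserman \cite{CO} relates the genus to the \emph{sum} of the two degrees. Taking the difference of a surface with itself, we find that each non-zero degree controls the genus separately.

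\begin{maintheorem}\label{thm:R4}
Let $\Sigma$ be a simple complete minimal surface in $\RR^4$ with finite total curvature, genus $g$ and density $\Theta$. If one of its Gauss maps has degree $d\ge2$, then
\[
g<(d-1)(\Theta-1).
\]
\end{maintheorem}

If $d=1$ then of course $g=0$. Hence, for a given density, a simple surface of large genus is either a complex curve or has two Gauss maps of large degree. A surface in $\RR^3$ with two embedded ends has $\Theta=2$ and $d=g+1$, so Theorem \ref{thm:R4} forces $g=0$ and $d=1$. This recovers Schoen's characterization of the catenoid \cite{Schoen}.

Section \ref{sec:background} collects what we need about framed surfaces and definable sets. Section \ref{sec:difference} introduces the difference surface, and Section \ref{sec:bezout} uses it to prove Theorem \ref{thm:bezout}. In Section \ref{sec:definable} we show that the period problem and the Morse index are definable. Theorem \ref{thm:complex} and Corollary \ref{cor:families} are proved in Section \ref{sec:complex}, and Theorem \ref{thm:R4} in Section \ref{sec:R4}.

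\section{Background}\label{sec:background}

\subsection{Framed surfaces}
A two-sided unbranched framed surface of finite type is given by a compact Riemann surface $\Sb$ of genus $g$, distinct points $P_1,\dots,P_r$ ($r\geq0$), and a meromorphic $1$-form $\Phi$ with values in $\CC^3$. We require that $\Phi\cdot\Phi=0$, that $\Phi$ has no zeros, and that its poles are exactly the $P_j$, of orders $n_j\ge1$. We call $(g;n_1,\dots,n_r)$ the \emph{type} and put $\Sigma=\Sb\setminus\{P_j\}$. The map $X=\re\int\Phi$ is a minimal immersion of the universal cover of $\Sigma$, equivariant under translations. Framed Bryant surfaces are described by the same data and have the same index \cite[Theorem 1.2]{MVP}.

The Gauss map $\gamma=[\Phi]$ takes values in a conic, which we identify with $\PP^1$, and it carries the same information as $N$. Its degree $d$ satisfies
\begin{equation}\label{eq:JM}
2d=2g-2+\sum n_j ,
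\end{equation}
and $d>0$ because our surfaces are non-flat. For any smooth conformal metric on $\Sb$ let
\[
L=-\Delta-|\nabla N|^2 .
\]
As points have zero capacity, $\Ind(\Sigma)$ is the number of negative eigenvalues of $L$ on $\Sb$ (see \cite{FC}). The \emph{nullity} $\Nul(\Sigma)$ is the dimension of $\ker L$. A bounded solution of $Lu=0$ on the complement of a finite set extends to an element of $\ker L$. By \cite[Theorem 1.1]{MVP} and Riemann--Roch (for immersed surfaces this is \cite[Theorem 1.1]{CM}),
\begin{equation}\label{eq:index}
3\Ind(\Sigma)\ge 2g-5+2\sum n_j .
\end{equation}
So only finitely many types occur in index at most $k$.

By \cite{FC} and Osserman's theorem \cite{Oss}, the complete immersed surfaces of finite index are exactly the framed surfaces for which $\re\Phi$ is exact on $\Sigma$. For these $n_j\ge2$, the multiplicity of the end $P_j$ is $m_j=n_j-1$, and $\Theta=\sum m_j$. Since $r\ge1$, \eqref{eq:JM} and \eqref{eq:index} give
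\begin{equation}\label{eq:dTheta}
2d+\Theta\le3\Ind(\Sigma)+2 .
\end{equation}

\subsection{Simple surfaces}\label{sub:simple}
Given a complete immersed minimal surface of finite total curvature, identify two of its points when they define the same oriented germ of surface. By analyticity the quotient is a Hausdorff immersed surface. The quotient map is a local isometry from a complete surface, hence a covering, and its degree is finite because the total curvature is finite and non-zero. The quotient is simple. Its index is no larger than that of the original surface, since test functions can be lifted. A surface is simple exactly when distinct points define distinct oriented germs, and by analytic continuation a simple complete surface is determined by any one of them.

\subsection{Definable sets}
\emph{Definable} will mean definable in the structure $\RR_{\rm an,exp}$, which is o-minimal \cite{vdDM}. Semialgebraic sets are definable, and any set described from definable sets by a first-order formula is definable. In particular, images and partial derivatives of definable maps are definable. We regard complex quasi-projective varieties as semialgebraic subsets of Euclidean spaces. We use the following results.

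\begin{enumerate}
\item[(D1)] A definable set has finitely many connected components, each of them definable and path connected \cite[Chapters 3 and 6]{vdD}.
\item[(D2)] Given a compact definable set and finitely many definable subsets, there is a homeomorphism onto a finite simplicial complex which takes each subset to a union of open simplices \cite[Chapter 8]{vdD}.
\item[(D3)] Let $A\subset W\times\RR^n$ be definable, with fibres $A_t$. There is a finite definable partition of $W$ such that over each piece the family of pairs $(\RR^n,A_t)$ is definably homeomorphic to a product \cite[Chapter 9]{vdD}. If $A$ and $W$ are semialgebraic, the partition and the homeomorphisms can be taken semialgebraic \cite{Hardt}.
\item[(D4)] Let $f$ be a semialgebraic function on $W\times[0,1]$ with $f(t,\cdot)$ integrable for every $t$. Then $t\mapsto\int_0^1f(t,s)\,ds$ is a polynomial in globally subanalytic functions and their logarithms, and so is definable (\cite{CLR}, \cite[Theorem 1.3]{ClM}).
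\end{enumerate}

\section{The difference surface}\label{sec:difference}

We first put the monotonicity formula in the form that we need. Let $C$ be a compact connected Riemann surface. Let $Y$ be a non-constant, harmonic, weakly conformal map from the complement of a finite subset of $C$ to $\RR^n$, and assume that $\partial Y$ is meromorphic on $C$.

Take $c\in C$ and a coordinate $t$ centered at $c$. The leading term of $\partial Y$ is $a\,t^{\nu-1}dt$, where $a\ne0$ and $a\cdot a=0$. We have $\nu\ne0$, since the residues of $\partial Y$ are real and a real null vector vanishes. Also $|\re(at^\nu)|=|a||t|^\nu/\sqrt2$. Hence there is an integer $o(c)$ such that
\[
|Y|\asymp|t|^{o(c)},\qquad |t|\,\frac{\partial}{\partial|t|}\log|Y|\longrightarrow o(c)\qquad\text{as }t\to0 .
\]
Namely, $o(c)=\nu$ if $\nu<0$ or if $Y(c)=0$, and $o(c)=0$ otherwise. We speak of a \emph{zero} of order $o(c)$ when $o(c)>0$, and of a \emph{pole} of order $-o(c)$ when $o(c)<0$. There are finitely many of each.

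\begin{lem}\label{lem:mono}
If the image of $Y$ is not contained in a plane, then the total order of the zeros of $Y$ is strictly less than the total order of its poles.
\end{lem}

\begin{proof}
In the metric induced by $Y$ we have $\Delta|Y|^2=4$. Therefore
\[
\Delta\log|Y|=\frac{2|Y^\perp|^2}{|Y|^4},
\]
where $Y^\perp$ is the normal part of the position vector. Integrate over the complement of small disks around the zeros, poles and branch points, and let the disks shrink. We get
\[
-2\pi\sum_{c\in C}o(c)=\int_C\frac{2|Y^\perp|^2}{|Y|^4}\,da\ge0 .
\]
If equality holds, then $Y$ is everywhere tangent. Differentiating shows that the second fundamental form satisfies $A(Y,\cdot)=0$. As $A$ is traceless it vanishes, and the image is planar.
\end{proof}

Now let $X_i:\Sigma_i\to\RR^n$, $i=1,2$, be complete minimal immersions of finite total curvature, with $n=3$ or $4$. By \cite{CO}, the forms $\Phi_i=2\partial X_i$ are meromorphic on the compactifications $\Sb_i$. For $n=3$ let $\gamma_i:\Sb_i\to\PP^1$ be the Gauss map. For $n=4$ identify $\CC^4$ with $\CC^2\otimes\CC^2$ so that the null vectors are the tensors $a\otimes b$. Writing locally $\Phi_i=a_i\otimes b_i$, the two Gauss maps are $[a_i]$ and $[b_i]$. We put $\gamma_i=[b_i]$ and assume that it is not constant. In both cases,
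\begin{equation}\label{eq:null}
\gamma_1(p)=\gamma_2(q)\ \Longrightarrow\ \text{all linear combinations of $\Phi_1(p)$ and $\Phi_2(q)$ are null.}
\end{equation}

Let $C$ be the normalization of the curve $\{(p,q)\in\Sb_1\times\Sb_2:\gamma_1(p)=\gamma_2(q)\}$. It is a finite union of compact Riemann surfaces, each of which maps onto $\Sb_1$ and onto $\Sb_2$. The \emph{difference surface} is the map
\[
Y(p,q)=X_1(p)-X_2(q),
\]
defined on $C$ away from the points lying over ends. It is harmonic, $\partial Y$ is meromorphic, and by \eqref{eq:null} it is weakly conformal. On a component where $Y$ is not constant, the direction of $\partial Y$ determines $\gamma_1(p)$. So this direction is not constant, the image is not planar, and Lemma \ref{lem:mono} applies.

Suppose $\gamma_1(p)=\gamma_2(q)$, with local degrees $\kappa$ at $p$ and $\lambda$ at $q$, and let $e=\gcd(\kappa,\lambda)$. In suitable coordinates the curve is $z^\kappa=w^\lambda$. So there are $e$ points of $C$ over $(p,q)$, and near each of them
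\begin{equation}\label{eq:branches}
z=t^{\lambda/e},\qquad w=\zeta\,t^{\kappa/e}
\end{equation}
for a root of unity $\zeta$. If $\kappa=\lambda$, then $\zeta$ runs over all $\kappa$-th roots of unity. Let $m_p$ be the multiplicity of $p$ if $p$ is an end and $0$ otherwise, and define $m_q$ likewise. Then $|X_1|=O(|z|^{-m_p})$ and $|X_2|=O(|w|^{-m_q})$, so
\begin{equation}\label{eq:poles}
\text{the poles of $Y$ over $(p,q)$ have total order at most }m_p\lambda+m_q\kappa .
\end{equation}

\section{Proof of Theorem \ref{thm:bezout}}\label{sec:bezout}

Since the surfaces have no oriented germ in common, $Y$ is not identically zero on any component of $C$. A component on which $Y$ is a non-zero constant has no zeros or poles, and we discard it. The local degrees in a fibre of $\gamma_i$ add up to $d_i$. Summing \eqref{eq:poles}, the total order of the poles of $Y$ is therefore at most $\Theta_1d_2+\Theta_2d_1$. By Lemma \ref{lem:mono}, the first inequality of the theorem follows from the next lemma.

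\begin{lem}
If $(p,q)$ is a tangency with $N_1(p)=N_2(q)$ and multiplicity $\mu$, then the zeros of $Y$ over $(p,q)$ have total order at least $\mu$.
\end{lem}

\begin{proof}
We may assume that the common point is the origin and the common normal is $e_3$. Write the surfaces as graphs of $u_1,u_2$ over the horizontal plane, with complex coordinate $\xi$, and let $F_i=\partial u_i/\partial\xi$. Let $\kappa,\lambda$ be the local degrees of the Gauss maps. The lowest order term of $u_i$ is a harmonic polynomial, so
\[
F_1(\xi)=a_1\xi^\kappa+O(|\xi|^{\kappa+1}),\qquad F_2(\xi)=a_2\xi^\lambda+O(|\xi|^{\lambda+1}),
\]
with $a_1a_2\ne0$ and real analytic remainders. Moreover $F_1-F_2$ vanishes to order exactly $\mu$.

Near a point of $C$ over $(p,q)$, let $\xi$ and $\eta$ be the horizontal parts of $X_1$ and $X_2$. Then
\[
F_1(\xi)=F_2(\eta),\qquad Y=\big(\xi-\eta,\ u_1(\xi)-u_2(\eta)\big).
\]
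In the coordinates of \eqref{eq:branches} we have $\xi=\alpha z+O(|z|^2)$ and $\eta=\beta w+O(|w|^2)$, with $\alpha\beta\ne0$. So each of the $e$ points is a zero of order at least $\min(\kappa,\lambda)/e$, and the total order is at least $\min(\kappa,\lambda)$. If $\kappa\ne\lambda$ or $a_1\ne a_2$, then $\mu=\min(\kappa,\lambda)$ and we are done.

Assume now that $\kappa=\lambda$ and $a_1=a_2$. On each of the $\kappa$ branches $\eta/\xi$ tends to $\zeta\beta/\alpha$, and the equation $F_1(\xi)=F_2(\eta)$ shows that this limit is a $\kappa$-th root of unity. Hence $\eta/\xi\to1$ on one branch. On that branch, integrating $dF_1$ along the segment from $\eta$ to $\xi$ gives, for small $t$ and some $c>0$,
\[
c\,|\xi|^{\kappa-1}|\xi-\eta|\le|F_1(\xi)-F_1(\eta)|=|F_2(\eta)-F_1(\eta)|=O(|\xi|^\mu).
\]
Thus $|\xi-\eta|=O(|t|^{\mu-\kappa+1})$. Also
\[
|u_1(\xi)-u_2(\eta)|\le|\xi-\eta|+|u_1(\eta)-u_2(\eta)|=O(|t|^{\mu-\kappa+1}).
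\]
This branch contributes at least $\mu-\kappa+1$, and each of the other $\kappa-1$ branches contributes at least $1$.
\end{proof}

Finally, \eqref{eq:dTheta} gives
\[
2(\Theta_1d_2+\Theta_2d_1)\le(2d_1+\Theta_1)(2d_2+\Theta_2)\le(3k_1+2)(3k_2+2),
\]
which is the second inequality of the theorem. \qed

\section{Definability of periods and index}\label{sec:definable}

\subsection{The variety of framed surfaces}
Fix a type $(g;n_1,\dots,n_r)$ with $d>0$. Every compact Riemann surface of genus $g$ embeds in $\PP^{g+1}$ as a curve of degree $2g+1$. The smooth connected curves of this degree and genus form an open subset of a Hilbert scheme, which we take with its reduced structure. Adding $r$ distinct marked points gives a quasi-projective variety with a smooth projective family of marked curves over it. The spaces of $1$-forms with poles of order at most $n_j$ at $P_j$ have constant dimension by Riemann--Roch, so they form an algebraic vector bundle.

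In the sum of three copies of this bundle, let $V$ be the set of triples $\Phi$ which satisfy $\Phi\cdot\Phi=0$, have no zeros, and have poles of order exactly $n_j$. Then $V$ is a quasi-projective variety, possibly reducible. It parametrizes, with repetitions, all framed surfaces $(\Sb_t,\Phi_t)$ of the given type. The curves $\Sb_t$ and $\Sigma_t$, the forms $\Phi_t$, the normals $N_t$ and the curvatures $K_t$ are semialgebraic families over $V$. We give $\Sb_t$ the metric induced by $\PP^{g+1}$ and denote by $L_t$ the corresponding operator.

\subsection{Periods}

\begin{lem}\label{lem:periods}
Let $\{S_t\}_{t\in W}$ be a semialgebraic family of smooth connected projective curves, each with finitely many points removed. Let $\Psi_t$ be a semialgebraic family of holomorphic $\CC^3$-valued $1$-forms on $S_t$. Then the set $W'$ of those $t$ for which $\re\Psi_t$ is exact is definable. Over $W'$, the function $(t,p,q)\mapsto\re\int_p^q\Psi_t$ is definable.
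\end{lem}

\begin{proof}
By the semialgebraic case of (D3), after a finite partition of $W$ we have a semialgebraic family of homeomorphisms $\theta_t:S\to S_t$ from one fixed connected semialgebraic set $S$. Fix a base point in $S$ and finitely many semialgebraic loops generating $\pi_1(S)$.

We also choose a semialgebraic family of paths from the base point to all points of $S$, with no continuity required in the end point. To do so, decompose $S$ semialgebraically into finitely many open simplices. For a point of one simplex, follow a fixed path to the barycenter and then a straight segment.

The images of these loops and paths under $\theta_t$ are continuous semialgebraic maps $[0,1]\to S_t$. Such a map is $C^1$ outside a finite set, has finite length, and stays in a compact subset of $S_t$. So the pull-back of $\re\Psi_t$ is integrable on $[0,1]$, and it is semialgebraic in all variables. By (D4) its integral is a definable function of $t$ and of the end point. The set $W'$ is the common zero set of the integrals over the loops, and over $W'$ the integrals over the paths give a primitive.
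\end{proof}

The lemma makes no compactness assumption on $W$. This is why we do not need to analyse how the surfaces degenerate.

Let $V'\subset V$ be the set where $\re\Phi_t$ is exact, and put
\[
T=\{(t,p):t\in V',\ p\in\Sigma_t\},\qquad X_{t,p}(q)=\re\int_p^q\Phi_t .
\]

\begin{prop}\label{prop:T}
The sets $V'$ and $T$ and the family of immersions $X_{t,p}$ are definable. So are the subsets of $T$ on which $X_{t,p}$ is an embedding, is simple, or satisfies \eqref{eq:normal}.
\end{prop}

\begin{proof}
The first sentence is Lemma \ref{lem:periods}. The immersions are proper, so they are embeddings exactly when they are injective. Injectivity and \eqref{eq:normal} are first-order conditions.

We claim that a surface is simple exactly when it has a point $q$ such that no $q'\ne q$ has the same position and normal, which is again a first-order condition. A covering of degree greater than one has no such point. On a simple surface, distinct points have distinct oriented germs, and tangencies between distinct germs of minimal surfaces are isolated. Hence only countably many points $q$ fail the condition.
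\end{proof}

\subsection{Index and nullity}

\begin{prop}\label{prop:index}
The functions $t\mapsto\Nul(\Sigma_t)$ and $t\mapsto\Ind(\Sigma_t)$ are bounded on $V$, and their level sets are definable.
\end{prop}

\begin{proof}
We first place all the kernels of the operators $L_t$ in one definable family, following \cite{MR} and \cite{EK}. Let $R_t$ be the ramification divisor of $\gamma_t$. These divisors form an algebraic family of constant degree $2d+2g-2$. Let $u\in\ker L_t$. On $\Sb_t\setminus R_t$ the map $N=N_t$ is a local diffeomorphism to the unit sphere, and in the spherical metric $\Delta u+2u=0$. Define the $\RR^3$-valued function
\[
Z=uN+\nabla u,
\]
with the gradient taken on the sphere. For any function $u$ on the sphere,
\[
\Delta(uN)=(\Delta u-2u)N+2\nabla u,\qquad \Delta(\nabla u)=\nabla\Delta u-2(\Delta u)N .
\]
Adding these, we see that $Z$ is harmonic. At a ramification point of order $\rho\ge1$ we have $|Z|=O(|z|^{-\rho})$, since $u$ is smooth on $\Sb_t$. Hence $\Psi=2\partial Z$ is meromorphic, with a pole of order at most $\rho+1\le2\rho$ there. Therefore
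\begin{equation}\label{eq:jacobi}
u=\Big\langle c+\re\int_q\Psi,\ N_t\Big\rangle ,
\end{equation}
where $c\in\RR^3$, $q\in\Sb_t\setminus R_t$, and $\Psi$ is a triple of $1$-forms with poles bounded by $2R_t$ and with exact real part.

The triples with poles bounded by $2R_t$ form an algebraic vector bundle over $V$. By Lemma \ref{lem:periods}, the functions \eqref{eq:jacobi} form a definable family with parameters $(t,\Psi,q,c)$. The members that are bounded and solve $L_tu=0$ are exactly the elements of $\ker L_t$, and both conditions are first-order. Now $\Nul(\Sigma_t)\ge j$ holds if and only if there are $j$ such members $u_1,\dots,u_j$ and $j$ points $q_1,\dots,q_j$ with $\det(u_a(q_b))\ne0$. So the level sets of the nullity are definable. The nullity is bounded by $3$ plus the real rank of the bundle.

Along a continuous path in $V$, the curves $\Sb_t\subset\PP^{g+1}$ and the maps $N_t$ vary continuously in the smooth topology. Hence each eigenvalue of $L_t$ is continuous. If the nullity is constant along the path, no eigenvalue can reach or leave zero, so the index is constant too. By (D1) the level sets of the nullity have in total finitely many components, all definable and path connected. The index is constant on each of them, and the proposition follows.
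\end{proof}

\section{Proof of Theorem \ref{thm:complex}}\label{sec:complex}

\begin{lem}\label{lem:compact}
The space $\MM_k$ is compact.
\end{lem}

\begin{proof}
The space is metrizable, since a member is determined by its graph function. The members of any sequence have principal curvatures bounded by $1$, so they are graphs with uniform estimates over tangent disks of a fixed radius. A subsequence therefore converges, in the smooth pointed sense, to a complete oriented minimal immersion satisfying \eqref{eq:normal}. The limit has index at most $k$, because a finite-dimensional space of compactly supported functions on which its second variation is negative definite can be transplanted to the approximating surfaces. Its simple quotient (Subsection \ref{sub:simple}) belongs to $\MM_k$ and has the same graph function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Let $n=\lceil(3k+2)^2/2\rceil$. Let $J$ be the map that sends a member of $\MM_k$ to the Taylor polynomial of order $n$, at the origin, of its graph function. It is a continuous map to a finite-dimensional vector space.

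Suppose that two members have the same image under $J$. If they had no oriented germ in common, their base points would form a tangency of multiplicity at least $n$ with equal normals, contrary to Theorem \ref{thm:bezout}. So they are the same simple surface $\Sigma$, with base points $p$ and $q$, and we must show that $p=q$.

For this we form the difference of $\Sigma$ with itself and remove the diagonal component of $C$. Since $\Sigma$ is simple, $Y$ is not identically zero on any remaining component. If $p\ne q$, all points of $C$ over $(p,q)$ lie on these components. The argument of Section \ref{sec:bezout} applies to them without change and gives $\mu(p,q)<2\Theta d\le n$, a contradiction. Thus $J$ is injective. By Lemma \ref{lem:compact} it is a homeomorphism onto the compact set $J(\MM_k)$.

By \eqref{eq:index} only finitely many types occur in $\MM_k$. In the disjoint union of the corresponding sets $T$, let $T_k$ be the subset where the immersion is simple, satisfies \eqref{eq:normal}, and has index at most $k$. It is definable by Propositions \ref{prop:T} and \ref{prop:index}, and it maps onto $\MM_k$. The Taylor coefficients of the graph function are rational expressions in finitely many derivatives of $X_{t,p}$ at $p$, so they are definable functions on $T_k$. Hence $J(\MM_k)$ is definable.

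Each invariant listed in the theorem takes finitely many values on $T_k$ and has definable level sets. For the type this is clear. For the index, the nullity and embeddedness it is Propositions \ref{prop:T} and \ref{prop:index}. For the pair $(\RR^3,X(\Sigma))$ it is (D3), applied to the definable family of images $X_{t,p}(\Sigma_t)$. The images of these level sets are finitely many definable subsets of $J(\MM_k)$, and (D2) gives the required triangulation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
In cases (1) and (2) there are finitely many types by \eqref{eq:index}. In case (3) all ends have multiplicity one, and by the theorem of Meeks, P\'erez and Ros \cite{MPR} their number is bounded in terms of the genus. So again there are finitely many types.

For each type, Propositions \ref{prop:T} and \ref{prop:index} show that the class is parametrized by a definable subset of $V$ in case (2), and of $T\times\RR^3$ in cases (1) and (3), where the last factor accounts for translations. By (D1) this subset has finitely many path components. A path in it is a deformation of the required kind.

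Along such a path in case (3), the immersions converge smoothly on compact subsets of the domain. The poles of $\Phi_t$ keep their exact orders, so $|X|\to\infty$ at the punctures, locally uniformly in the parameter. Hence the embedded images vary continuously in the topology of smooth convergence on compact subsets of $\RR^3$.
\end{proof}

\section{Proof of Theorem \ref{thm:R4}}\label{sec:R4}

After a reflection of $\RR^4$ we may assume that the Gauss map in question is the map $\gamma=[b]$ of Section \ref{sec:difference}. Form the difference of $\Sigma$ with itself and remove the diagonal component. The remaining curve $C'$ is non-empty because $d\ge2$.

We claim that $Y$ is not constant on any component of $C'$. If $Y\equiv0$ on a component, then two distinct points of $\Sigma$ have the same oriented germ, which is impossible for a simple surface. Suppose that $Y\equiv c\ne0$ on a component. This component maps onto $\Sb$. Choose a fibre of $\gamma$ that contains no end. For each $p$ in the fibre there is then a $q$ in the fibre with $X(q)=X(p)-c$. But a non-empty finite subset of $\RR^4$ cannot be mapped into itself by a non-trivial translation. This proves the claim, so Lemma \ref{lem:mono} applies to every component of $C'$.

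Let $\kappa_p$ be the local degree of $\gamma$ at $p$. By \eqref{eq:branches} there are $\kappa_p-1$ points of $C'$ over $(p,p)$. If $p$ is not an end, each of them is a zero of $Y$. By the Riemann--Hurwitz formula, the total order of the zeros is therefore at least
\[
2d+2g-2-\sum_{\text{ends }p}(\kappa_p-1).
\]
If $p$ is an end, $Y$ has at worst a pole of order $m_p$ at each of these $\kappa_p-1$ points. Using \eqref{eq:poles} for the pairs $p\ne q$, the total order of the poles is at most
\[
\sum_{\text{ends }p}m_p\big(2(d-\kappa_p)+\kappa_p-1\big)=(2d-2)\Theta-\sum_{\text{ends }p}m_p(\kappa_p-1).
\]
Lemma \ref{lem:mono} now gives
\[
2g<2(d-1)(\Theta-1)-\sum_{\text{ends }p}(m_p-1)(\kappa_p-1)\le2(d-1)(\Theta-1),
\]
as required. \qed

\end{document}
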